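\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem*{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\J}{\mathcal J}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\taut}{taut}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}

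\begin{document}

\title{The class of the Jacobian locus in genus six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the work of Schottky and Igusa, the Jacobians of genus $4$ form a
divisor of class $8\lambda_1$ in $\A_4$. In genus $5$ the cohomology
class of the Jacobian locus is given by a formula of Faber. Here we
determine this class in genus $6$. Besides the $\lambda$ classes, the
answer involves the product locus $\A_1\times\A_5$, and it has integer
coefficients. We also determine all algebraic cohomology classes on
$\A_6$ of codimension at most $8$.
\end{abstract}

\maketitle
\setlength{\parskip}{.1in}

\section{Introduction}

What is the class of the locus of Jacobians in the moduli space $\A_g$
of principally polarized abelian varieties? Let $\J_g\subset\A_g$ be
the closure of this locus, and let $\lambda_i$ be the Chern classes of
the Hodge bundle. For $g\le3$ one has $\J_g=\A_g$, while the theorem of
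Schottky and Igusa (\cite{ig}) gives $[\J_4]=8\lambda_1$. In higher
genus three results bear on the question:

\noindent - Faber's computation (\cite{fa}) of the projection of
$[\J_g]$ to the tautological ring $R^*(\A_g)$, the ring generated by
the $\lambda_i$. For $g=5,6$ it reads
\begin{equation}\label{faber}
\begin{aligned}
\taut[\J_5]&=72\lambda_1\lambda_2-48\lambda_3,\\
\taut[\J_6]&=384\lambda_1\lambda_2\lambda_3-1152\lambda_2\lambda_4
+\tfrac{474048}{691}\lambda_1\lambda_5 .
\end{aligned}
\end{equation}

\noindent - Ta\"ibi's computation (\cite{ht}, Appendix) of the
intersection cohomology of the Satake compactification in low genus.
For $g\le5$ it is tautological, so the first line of (\ref{faber}) is
the actual cohomology class of $\J_5$. For $g=6$ there are additional
classes.

\noindent - The theorem of Canning, Oprea and Pandharipande
(\cite{cop}, see also \cite{il} for higher genus) that
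$[\A_1\times\A_5]$ is not tautological in the Chow ring of $\A_6$.

So genus $6$ is the first in which these results leave the class of
the Jacobian locus undetermined. We compute it in this paper. All
moduli spaces are regarded as complex Deligne--Mumford stacks, and
cohomology has rational coefficients unless otherwise stated.

\begin{theoremalpha}\label{main}
In $H^{12}(\A_6)$ one has
$$[\J_6]=384\,\lambda_1\lambda_2\lambda_3-1152\,\lambda_2\lambda_4
+528\,\lambda_1\lambda_5+40\,\lambda_1\,[\A_1\times\A_5].$$
\end{theoremalpha}

In terms of the tautological projection, this says that the product
locus accounts for the whole difference between $[\J_6]$ and Faber's
class.

\begin{introcorollary}
In $H^{12}(\A_6)$ one has
$$[\J_6]-\taut[\J_6]=40\,\lambda_1\bigl([\A_1\times\A_5]-
\taut[\A_1\times\A_5]\bigr)\neq0 .$$
On the complement of $\A_1\times\A_5$ the class of $\J_6$ is a
polynomial in the $\lambda_i$.
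\end{introcorollary}

The existence of such a formula comes from a more general statement.
Recall that the classes of algebraic cycles of codimension $k$ lie in
the pure part $W_{2k}H^{2k}$ of the cohomology.

\begin{theoremalpha}\label{pure}
For $k\le8$ the map $(a,b)\mapsto a+b\,[\A_1\times\A_5]$ is an
isomorphism
$$R^k(\A_6)\oplus R^{k-5}(\A_6)\longrightarrow W_{2k}H^{2k}(\A_6).$$
\end{theoremalpha}

As a second application we obtain the class of $\A_2\times\A_4$
(Corollary \ref{a2a4}). These results are about cohomology, and we do
not know whether the formulas hold in the Chow ring. The surjectivity
in Theorem \ref{pure}, hence also Theorem \ref{main}, uses Ta\"ibi's
theorem, which rests on Arthur's endoscopic classification.

Both theorems are proved by means of a linear map
$$\rho:H^k(\A_6,\R)\longrightarrow H^{k-10}(\A_4,\R),$$
built from the cusp form $\Delta$ of weight $12$. It depends only on
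the restriction of a class to a punctured neighbourhood of the boundary
stratum $\A_4$. It kills the tautological ring, and its values on the
cycles above are periods of $\Delta$. The same map shows that part of
the intersection cohomology dies on $\A_6$. The construction is an
explicit case of the description of boundary cohomology through the
theorems of Nomizu and Kostant (\cite{no}, \cite{ko}). The idea that
cycles restrict at the boundary to cycles with coefficients in a local
system goes back, for special cycles of orthogonal groups, to Funke
and Millson (\cite{fm}).

\section{Preliminaries on the cohomology of $\A_6$}

\subsection{The tautological projection}
By van der Geer (\cite{vdg}), the subring $R^*(\A_g)$ of the rational
Chow ring has as a basis the square-free monomials in
$\lambda_1,\dots,\lambda_{g-1}$. Let $\overline\A_g$ be a smooth
projective toroidal compactification. By \cite{cmop}, the class
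$\lambda_g$ vanishes on its boundary, so that the pairing
$$\langle\alpha,\alpha'\rangle=\int_{\overline\A_g}
\overline\alpha\cdot\overline\alpha'\cdot\lambda_g$$
on $CH^*(\A_g)$ does not depend on the extensions
$\overline\alpha,\overline\alpha'$. It is perfect on $R^*(\A_g)$, and
$\taut:CH^*(\A_g)\to R^*(\A_g)$ denotes the orthogonal projection. This
map is $R^*(\A_g)$-linear. We write $P=[\A_1\times\A_5]$. The formulas
of \cite{cmop} for product loci give
\begin{equation}\label{products}
\taut P=\tfrac{2730}{691}\lambda_5,\qquad
\taut[\A_2\times\A_4]=\tfrac{3003}{691}\lambda_3\lambda_5,\qquad
\taut[\A_1\times\A_3]=20\lambda_3,
\end{equation}
the last one on $\A_4$. In (\ref{faber}), $[\J_g]$ is the class of the
reduced substack. The Torelli morphism of stacks
$\Tor:\M_g^{ct}\to\A_g$ satisfies $\Tor_*[\M_g^{ct}]=2[\J_g]$ for
$g\ge3$.

\begin{lemma}\label{homological}
If $\alpha\in CH^k(\A_g)$ is zero in cohomology, then $\taut\alpha=0$.
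Hence $R^*(\A_g)$ injects into cohomology, and a cycle whose cohomology
class is tautological is cohomologous to its projection.
\end{lemma}

\begin{proof}
By \cite{de}, Cor. 8.2.8, the cohomology class of $\overline\alpha$ is
a Gysin image from a resolution of the boundary. Since $\lambda_g$
vanishes there, $\overline\alpha\cdot\lambda_g$ is zero in cohomology.
\end{proof}

\subsection{Intersection cohomology}\label{ih}
Let $X=\A_6\sqcup\A_5\sqcup\dots\sqcup\A_0$ be the Satake
compactification of the coarse moduli space. It is projective of
dimension $21$. Let $X_r$ be the closure of $\A_r$ and let
$h\in H^2(X)$ be an ample class. We normalize the intersection complex
$\IC$ so that it restricts to $\Q$ on $\A_6$. We need the following
standard facts (\cite{bbd}).

\noindent (a) The restriction $\res^k:IH^k(X)\to H^k(\A_6)$ is the
transpose of the natural map $H^{42-k}_c(\A_6)\to IH^{42-k}(X)$.

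\noindent (b) The derived direct image of $\Q$ under
$\overline\A_6\to X$ is the sum of $\IC$ and of a complex supported on
$X_5$. So $IH^*(X)$ is a direct summand of the $H^*(X)$-module
$H^*(\overline\A_6)$, compatibly with the maps from $H^*_c(\A_6)$ and
to $H^*(\A_6)$. In particular the image of $\res^k$ is
$W_kH^k(\A_6)$.

\noindent (c) Multiplication by $h$ is injective on $IH^k(X)$ for
$k\le20$.

\noindent (d) At a point of $\A_r$, $r<6$, the stalk of $\IC$ has
cohomology only in degrees $\le20-\dim\A_r$. (With a level structure
the boundary components form a topological stratification, and $X$ is
a finite quotient of that compactification.)

By Ta\"ibi's theorem (\cite{ht}, Appendix), the Poincar\'e polynomial
of $IH^*(X)$ is
$$\prod_{i=1}^6(1+t^{2i})+t^{10}(1+t^2)\prod_{i=1}^4(1+t^{2i}).$$
The two terms come from the Arthur parameters $[13]$ and
$\Delta_{11}[2]\boxplus[9]$. Thus
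\begin{equation}\label{betti}
\dim IH^{2k}(X)=1,\,1,\,1,\,2,\,2,\,4,\,6,\,6,\,7
\qquad\text{for }k=0,\dots,8 .
\end{equation}

\subsection{Differential forms near the stratum $\A_4$}\label{coord}
Write a point of the Siegel space $\HH_6$ as
$$\begin{pmatrix}T&W\\ W^t&\tau\end{pmatrix},\qquad \tau\in\HH_4,$$
with $T$ of size $2\times2$. Define real matrices $x,y$ of size
$2\times4$ and real symmetric matrices $S,Y$ of size $2\times2$ by
$$W=x+y\tau,\qquad T-y\tau y^t=S+iY .$$
Then $(S,Y,x,y,\tau)$ are coordinates on $\HH_6$, the only constraint
on $(S,Y,x,y)$ being $Y>0$. The action of the stabilizer
$\Gamma\subset\Sp_{12}(\Z)$ of the boundary component $\HH_4$ is
generated by the maps sending $(T,W,\tau)$ to
\begin{enumerate}
\item[(i)] $(\gamma T\gamma^t,\ \gamma W,\ \tau)$, with
$\gamma\in\GL_2(\Z)$;
\item[(ii)] $(T+m\tau m^t+mW^t+Wm^t+\kappa,\ W+m\tau+n,\ \tau)$, with
$m,n$ integral and $\kappa$ integral symmetric;
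\item[(iii)] $(T,\ W,\ \tau+b)$, with $b$ integral symmetric;
\item[(iv)] $(T-W\tau^{-1}W^t,\ W\tau^{-1},\ -\tau^{-1})$.
\end{enumerate}
For a relatively compact open set $V\subset\A_4$, let
$D(V,c)\subset\HH_6$ be the set where $[\tau]\in V$ and the minimum of
$Y$ on $\Z^2\setminus0$ is larger than $c$. By reduction theory, for
large $c$ the quotient $\Gamma\backslash D(V,c)$ is an open substack of
$\A_6$. As $V$ shrinks to a point and $c\to\infty$, these open sets are
cofinal among the intersections with $\A_6$ of the neighbourhoods of
that point in $X$ (\cite{bb}).

Consider the symmetric $2\times2$ matrix of $1$-forms
$$\theta=dS-y\,dx^t-dx\,y^t,$$
and for a row vector $\ell=(\ell_1,\ell_2)$ set
$$\Omega(\ell)=\bigwedge_{k=1}^4 d(\ell x)_k\wedge d(\ell y)_k,\qquad
\Psi(\ell)=\Omega(\ell)\wedge(\ell\theta)_1\wedge(\ell\theta)_2 .$$
The $10$-form $\Psi(\ell)$ is a homogeneous polynomial of degree $10$
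in $\ell$, and we write $\Psi(\ell)=\sum_n\Psi_n\ell_1^n\ell_2^{10-n}$.
Let $w_1,w_2$ be the rows of $W$. For fixed $\tau$ and integral $\ell$,
the form $\Omega(\ell)$ is the pullback by $\ell_1w_1+\ell_2w_2$ of the
invariant volume form of mass $1$ on the abelian fourfold $A_\tau$.

\begin{lemma}\label{psi}
The form $\Psi(\ell)$ is closed and invariant under \emph{(ii), (iii),
(iv)}. Its pullback under \emph{(i)} is
$\det(\gamma)\Psi(\ell\gamma)$.
\end{lemma}

\begin{proof}
We have
$d(\ell\theta)_j=\sum_k\bigl(d(\ell x)_k\wedge dy_{jk}-d(\ell y)_k\wedge
dx_{jk}\bigr)$, and the product of this form with $\Omega(\ell)$ is
zero. So $\Psi(\ell)$ is closed. The maps (ii), (iii), (iv) fix $Y$ and
send $(x,y,S)$ respectively to
\begin{gather*}
(x+n,\ y+m,\ S+mx^t+xm^t+\kappa),\\
(x-yb,\ y,\ S-yby^t),\qquad (y,\ -x,\ S-xy^t-yx^t).
\end{gather*}
Each of them preserves $\theta$ and $\Omega(\ell)$. Finally (i) pulls
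$\Omega(\ell)$ back to $\Omega(\ell\gamma)$, and the row $\ell\theta$
to $(\ell\gamma\theta)\gamma^t$.
\end{proof}

\subsection{The map $\rho$}\label{rho}
Let $r_n=\int_0^{i\infty}\Delta(z)z^n\,dz$. For odd $n$ these periods
are real. They are non-zero because $\Delta$ is positive on the
imaginary axis. By \cite{ma},
\begin{equation}\label{manin}
r_1:r_3:r_5=48:-25:20 .
\end{equation}
Let $r$ be the linear functional on real binary forms of degree $10$
defined by $r(\ell_1^n\ell_2^{10-n})=\re r_n$.

For $Y>0$ let $z=z(Y)$ be the root of $(z,1)Y(z,1)^t$ in the upper half
plane. Put $\eta_n=\re(\Delta(z)z^ndz)$. Then
$$\sum_n\eta_n\wedge\Psi_n=\re\bigl(\Delta(z)\,dz\wedge\Psi(z,1)\bigr)$$
is $\Gamma$-invariant. Indeed, for $\gamma\in\SL_2(\Z)$ this follows
from Lemma \ref{psi}, since $\Delta$ has weight $12$. The matrix
$\gamma=\mathrm{diag}(-1,1)$ replaces $z$ by $-\overline z$, and
therefore replaces the form in parentheses by its conjugate.

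We now cut this form off near the cusps. Let $\phi_\infty$ be a smooth
function of $\operatorname{Im}z$, equal to $0$ for
$\operatorname{Im}z\le2$ and to $1$ for $\operatorname{Im}z\ge3$. Let
$\phi_q$, $q\in\mathbb P^1(\Q)$, be its translates under $\SL_2(\Z)$,
and set
$$\eta^0_n=\eta_n-d\Bigl(\sum_q\phi_q(z)\int_q^z\eta_n\Bigr).$$
The $\eta_n^0$ are closed, and $\sum\eta^0_n\wedge\Psi_n$ is still
$\Gamma$-invariant. The $\eta_n^0$ vanish outside a subset of the upper
half plane which is compact modulo $\SL_2(\Z)$, and
$\int_0^{i\infty}\eta_n^0=\re r_n$.

Let $\nu$ be a smooth compactly supported function on $\R$ with
non-zero integral, and put $u=\log\det Y$. Consider the closed
$2$-forms
$$\chi_n=\eta_n^0\wedge\nu(u)\,du$$
on the cone $Y>0$. Let $\chi_{n,R}$ be their pullbacks by
$Y\mapsto Y/R$. Given a compactly supported form $\beta$ on $\A_4$, we
define
$$\Phi_R(\beta)=\sum_n\chi_{n,R}\wedge\Psi_n\wedge\beta .$$
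By \S\ref{coord}, for large $R$ this is a compactly supported form on
$\A_6$, of degree $12+\deg\beta$. For $R\to\infty$ its support is
eventually contained in any given neighbourhood in $X$ of the support
of $\beta$. The map $\Phi_R$ commutes with $d$. Changing $R$ translates
$\nu$, which changes $\nu(u)du$ by the differential of a compactly
supported function. So, for closed $\beta$, the class of
$\Phi_R(\beta)$ in $H^*_c(\A_6,\R)$ does not depend on $R$. By
Poincar\'e duality we can define
$\rho:H^k(\A_6,\R)\to H^{k-10}(\A_4,\R)$ by
$$\int_{\A_4}\rho(\alpha)\wedge\beta=\int_{\A_6}\alpha\wedge
\Phi_R(\beta),\qquad[\beta]\in H_c^{30-k}(\A_4,\R).$$

\begin{lemma}\label{linear}
One has $\rho(\lambda_i\alpha)=\lambda_i\rho(\alpha)$, where on the
right $\lambda_i$ is the class on $\A_4$. In particular $\rho$ vanishes
on $R^*(\A_6)$.
\end{lemma}

\begin{proof}
For elements of $\Gamma$ the automorphy factor of the Hodge bundle is
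block triangular. One diagonal block lies in $\GL_2(\Z)$ and the other
is the automorphy factor in genus $4$. The first defines a flat bundle,
whose real Chern classes vanish. Hence on $\Gamma\backslash D(V,c)$ the
class $\lambda_i$ is pulled back from $\A_4$. This gives the formula.
For degree reasons $\rho(1)=0$, whence the last assertion.
\end{proof}

\section{The pure cohomology of $\A_6$}

We begin by computing $\rho$ on algebraic cycles. Let $M$ be smooth,
let $f:M\to\A_6$ be proper, and let $K\subset\A_4$ be compact. We call
$f$ \emph{admissible over $K$} if $M$ is open in a smooth stack
$\overline M$ and $f$ extends to $\overline f:\overline M\to X$, proper
over a neighbourhood of $K$, with the following property. Every point
of $\overline f^{-1}(K)$ has a chart, with $t_1,\dots,t_m$ among its
coordinates, in which $M=\{t_1\cdots t_m\ne0\}$ and $f$ is given by a
period matrix with $W$ and $\tau$ holomorphic and
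\begin{equation}\label{period}
T=\frac1{2\pi i}\sum_{e=1}^m(\log t_e)\,v_ev_e^t+
\text{(holomorphic)} .
\end{equation}
Here the $v_e$ span $\Z^2$, and any two of them either agree up to sign
or form a basis.

Let $\Sigma$ be the part of $\overline f^{-1}(\A_4)$, inside these
charts, where exactly two of the $t_e$ vanish. Near a point of $\Sigma$
we use a transformation (i) to make the two vectors $v_e$ the standard
basis. With this choice we restrict the smooth form $\Omega(\ell)$ to
$\Sigma$.

\begin{lemma}\label{limit}
There is a constant $c\ne0$, depending only on $\nu$ and proportional
to $\int\nu$, with the following property. If $\beta$ is a closed form
of degree $2\dim M-12$ with support in $K$, and $f$ is admissible over
$K$, then
$$\int_{\A_4}\rho(f_*[M])\wedge\beta=
c\int_\Sigma r\bigl(\ell_1\ell_2\,\Omega(\ell)\bigr)\wedge\beta .$$
\end{lemma}

\begin{proof}
The left side equals $\int_Mf^*\Phi_R(\beta)$ for all large $R$, and we
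let $R\to\infty$. By properness, finitely many of the above charts
cover the support of the integrand for all large $R$. We take them so
small that the period matrix lies in a region $D(V,c')$ as in
\S\ref{coord}. By a partition of unity it suffices to find the limit of
$\int\varphi\,f^*\Phi_R(\beta)$, with $\varphi$ smooth and compactly
supported in one chart.

Write $t_e=\exp 2\pi i(a_e+is_e)$, with $a_e\in\R/\Z$ and $s_e>0$. The
functions $x,y,\tau$ are smooth on the chart, and
$$S=\sum a_ev_ev_e^t+\text{(smooth)},\qquad
Y=\sum s_ev_ev_e^t+\text{(smooth)} .$$

We first check that, on the support of the integrand, the numbers
$\sigma_e=s_e/R$ are bounded and $Y/R$ stays in a fixed compact subset
of the cone. There $\det(Y/R)$ is bounded, and the minimum of $Y/R$ on
$\Z^2\setminus0$ is bounded away from zero. Evaluate $Y/R$ on a
primitive vector orthogonal to $v_e$. This shows that for each $e$
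there is an $e'$, with $v_{e'}\ne\pm v_e$, such that $\sigma_{e'}$ is
bounded away from zero. Hence $Y'=\sum\sigma_ev_ev_e^t$ is uniformly
positive definite, and $Y/R=Y'+O(1/R)\ge Y'/2$. Therefore
$\det Y'=\sum_{e<e'}\sigma_e\sigma_{e'}\det(v_e,v_{e'})^2$ is bounded,
and so is each $\sigma_e$.

Now expand the integrand in the $da_e$, the $ds_e$ and the
differentials of the remaining coordinates. The form $\chi_{n,R}$ has
bounded coefficients with respect to the entries of
$$d(Y/R)=\frac1R\sum v_ev_e^t\,ds_e+\frac1R\,\text{(smooth)} .$$
The forms $\Psi_n\wedge\beta$ are polynomials in the $da_e$ whose
coefficients are smooth forms. A term of top degree contains every
$ds_e$. Each $ds_e$ comes either from the displayed sum, or from a
smooth form. In the second case it carries a factor
$|t_e|=e^{-2\pi s_e}$. If exactly $j$ of them come from the displayed
sum, the integral of the term is $O(R^{j-2})$, because $s_e=O(R)$. So
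only the terms with $j=2$ survive in the limit. They are indexed by the
pairs $\{e,e'\}$ with $v_e\neq\pm v_{e'}$.

Fix such a pair, say $\{1,2\}$. By $\Gamma$-invariance we may assume
that $v_1,v_2$ is the standard basis. Use $\sigma_1,\sigma_2$ as
variables in place of $s_1,s_2$. They range over a bounded set, and the
term is bounded by a constant times $\prod_{e>2}e^{-2\pi s_e}$. So
dominated convergence applies. Pointwise, $t_1,t_2\to0$ and
$Y/R\to\mathrm{diag}(\sigma_1,\sigma_2)$. If $da_1$ or $da_2$ comes
from a smooth form, the contribution tends to $0$. Hence both come from
$(\ell\theta)_1\wedge(\ell\theta)_2$, which contributes
$\ell_1\ell_2\,da_1\wedge da_2$.

The map $(z,u)$ identifies the quadrant of positive diagonal matrices
with $(0,i\infty)\times\R$. So the integral of $\chi_n$ over the
quadrant is $\re r_n\cdot\int\nu$, up to a fixed sign. After
integrating in $a_1,a_2,\sigma_1,\sigma_2$, the limit of the term is
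$$\pm\Bigl(\int\nu\Bigr)\int_{t_1=t_2=0}\varphi\;
r\bigl(\ell_1\ell_2\,\Omega(\ell)\bigr)\wedge\beta .$$
The sign is always the same, since all orientations are the complex
ones and $\Omega(\ell),\beta$ have even degree. Summing over the pairs
and over the charts gives the Lemma.
\end{proof}

From now on we scale $\nu$ so that $c=4/r_1$. Let $\X_g\to\A_g$ be the
universal abelian variety, and let $\A_g'$ be Mumford's partial
compactification by degenerations of torus rank one (\cite{mu}). The
boundary of $\A_g'$ is the stack $[\X_{g-1}/\mu_2]$, and $\A'_g$ is
proper over the open subset $\A_g\sqcup\A_{g-1}$ of the Satake
compactification. The locus of decomposable fourfolds has real
dimension $14$. Hence every class in $H^{18}_c(\A_4,\R)$ or
$H^{20}_c(\A_4,\R)$ has a representative whose support avoids it.

\begin{lemma}\label{product}
One has $\rho(P)=1$.
\end{lemma}

\begin{proof}
Let $\beta$ have degree $20$ and support $K$ in the indecomposable
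locus. Take $M=\A_1\times\A_5$ and $\overline M=\Mb_{1,1}\times\A_5'$.
In the product of the two Satake compactifications the preimage of $K$
is $\{\infty\}\times K$. So $\overline f$ is proper over a
neighbourhood of $K$. Here $T$ is diagonal, and (\ref{period}) holds
with $t_e=\exp(2\pi iT_{ee})$ and the standard basis. Thus $f$ is
admissible.

Over $K$ the stack $\Sigma$ is $B\mu_2\times[\X_4/\mu_2]$. It is
covered with degree $4$ by $\X_4$, on which $w_1=0$ and $w_2$ is the
fibre coordinate. The integral of $\Omega(\ell)$ over a fibre is
$\ell_2^8$. By Lemma \ref{limit},
\[\int_{\A_4}\rho(P)\,\beta=\frac4{r_1}\cdot\frac14\,
r(\ell_1\ell_2^9)\int_{\A_4}\beta=\int_{\A_4}\beta .\qedhere\]
\end{proof}

\begin{lemma}\label{kernel}
The kernel of $\res^{12}:IH^{12}(X)\to H^{12}(\A_6)$ has dimension at
least $2$.
\end{lemma}

\begin{proof}
By \S\ref{ih}(a), we must show that the image of $H^{30}_c(\A_6)$ has
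codimension at least $2$ in $IH^{30}(X)$. By \S\ref{ih}(b), the class
$P$ lifts to some $\widetilde P\in IH^{10}(X)$. The main step is the
following.

\begin{claim}\label{nonzero}
The restriction of $h^{10}\widetilde P$ to
$H^{30}(X_4,\IC_{|X_4})$ is not zero.
\end{claim}

We first deduce the Lemma. Suppose that $a\,h^{10}\widetilde P+b\,h^{15}$
comes from $H^{30}_c(\A_6)$. Then it restricts to zero on $X_4$. So
does $h^{15}$, because $\dim X_4=10$. By the Claim, $a=0$. By
\S\ref{ih}(b), the pullback of $b\,h^{15}$ to $\overline\A_6$ now
vanishes on the boundary. But the boundary contains a subvariety which
is generically finite over the $15$-dimensional variety $X_5$, and
$h^{15}$ has positive degree on it. Hence $b=0$.

\emph{Proof of the Claim.} Let $j:\A_6\to X$ be the inclusion, and let
$U\subset\A_4$ be the open set where the automorphism group is
$\{\pm1\}$. By \S\ref{coord}, the restriction of $R^{10}j_*\Q$ to $U$
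is the local system attached to the representation
$H^{10}(\Gamma_0,\Q)$ of $\Sp_8(\Z)$, where $\Gamma_0$ is the kernel of
the action of $\Gamma$ on $\HH_4$. Finite dimensional representations
of $\Sp_8(\Z)$ over $\Q$ are semisimple (\cite{bms}, \S16), so this
local system is semisimple.

The class $P$ defines a section of it, and this section is not zero. To
see this, take a $20$-form $\beta$ of integral $1$ supported very close
to a point of $U$, and take $R$ large. Then $\Phi_R(\beta)$ is
supported in an arbitrarily small neighbourhood of that point in $X$.
By Lemma \ref{product} it pairs non-trivially with $P$. Therefore the
section $P:\Q_U\to R^{10}j_*\Q_{|U}$ has a left inverse.

Put $\mathcal K=\IC_{|X_4}$, and view $\widetilde P$ as a morphism
$\Q_{X_4}\to\mathcal K[10]$. By \S\ref{ih}(d), over $U$ the complex
$\mathcal K$ lies in degrees $\le10$. So over $U$ the morphism
$\widetilde P$ has the left inverse
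$$\mathcal K[10]\to\mathcal H^{10}(\mathcal K)\to R^{10}j_*\Q\to\Q .$$
Hence $\widetilde P:H^{20}_c(U)\to H^{30}_c(U,\mathcal K)$ is
injective.

Again by \S\ref{ih}(d), the compactly supported cohomology of
$\mathcal K$ on $\A_4\setminus U$ lies in degrees $\le18+10$. On
$\A_r$, $r\le3$, it lies in degrees $\le20+\dim\A_r\le26$. Thus
$H^{29}(X_4\setminus U,\mathcal K)=0$, and
$H^{30}_c(U,\mathcal K)\to H^{30}(X_4,\mathcal K)$ is injective. Since
$h^{10}\in H^{20}(X_4)$ is the image of a non-zero element of
$H^{20}_c(U)$, the Claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
Suppose that $a+bP=0$ in $H^{2k}(\A_6)$. By Lemmas \ref{linear} and
\ref{product}, applying $\rho$ shows that $b$ vanishes in
$H^*(\A_4)$. Since $k-5\le3$, the spaces $R^{k-5}(\A_6)$ and
$R^{k-5}(\A_4)$ have the same monomial basis. So $b=0$, and then $a=0$,
by Lemma \ref{homological}. The map is therefore injective. For
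$k=0,\dots,8$ its source has dimension
$$1,\,1,\,1,\,2,\,2,\,4,\,4,\,4,\,5 .$$
By Lemma \ref{kernel} and \S\ref{ih}(c), the kernel of $\res^{2k}$ has
dimension at least $2$ for $k=6,7,8$. By (\ref{betti}), the same nine
numbers are then upper bounds for the dimension of the image of
$\res^{2k}$. This image is $W_{2k}H^{2k}(\A_6)$.
\end{proof}

\section{The Jacobian locus in $\A_6$}

We now prove Theorem \ref{main}. By Theorem \ref{pure} there are
$a\in R^6(\A_6)$ and $b\in\Q$ such that
$$[\J_6]=a+b\,\lambda_1P .$$
By Lemmas \ref{linear} and \ref{product}, $\rho[\J_6]=b\lambda_1$.

\begin{claim}\label{forty}
One has $\rho[\J_6]=40\lambda_1$.
\end{claim}

The Claim gives $b=40$, since $\lambda_1\ne0$ in $H^2(\A_4)$. By Lemma
\ref{homological}, $a=\taut[\J_6]-40\lambda_1\taut P$. By (\ref{faber})
and (\ref{products}), the coefficient of $\lambda_1\lambda_5$ in $a$ is
$$\frac{474048-40\cdot2730}{691}=528,$$
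and the other two coefficients are those of (\ref{faber}). This yields
Theorem \ref{main} and its Corollary.

\begin{proof}[Proof of the Claim]
Let $\beta$ be closed of degree $18$, with support $K$ in the
indecomposable locus. Take $f=\Tor:\M_6^{ct}\to\A_6$ and
$\overline M=\Mb_6$. The Torelli map extends to a proper map
$\Mb_6\to X$, which sends a stable curve to the Jacobian of its
normalization. A stable curve lying over $K$ has a dual graph $G$ with
first Betti number $2$. On its Kuranishi space the period matrix has
the form (\ref{period}), with $W$ and $\tau$ holomorphic (\cite{na}).
The $t_e$ are the smoothing parameters of the non-separating nodes, and
$v_e\in H^1(G,\Z)\cong\Z^2$ is the class of the corresponding edge.
After contracting the separating edges, $G$ is a subdivision of either
a bouquet of two circles or the theta graph. So, in a suitable basis,
each $v_e$ is one of $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$. Hence $f$ is
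admissible over $K$.

The irreducible curves with two nodes are dense in $\Sigma$. Their
locus is covered with degree $8$ by $\M_{4,4}$, through the map which
takes $(C,p_1,q_1,p_2,q_2)$ and glues $p_i$ to $q_i$. On this cover
$A_\tau=JC$, and $w_i$ is the Abel--Jacobi image of $p_i-q_i$
(\cite{fay}, Ch. III). The integral of $\Omega(\ell)$ over a fibre of
$\M_{4,4}\to\M_4$ is therefore the degree of the map
$$C^4\to JC,\qquad
(p_1,q_1,p_2,q_2)\mapsto\ell_1(p_1-q_1)+\ell_2(p_2-q_2).$$
The sum map $C^4\to JC$ has degree $4!$. Multiplying one summand by an
integer $n$ multiplies the pullback of the volume form by $n^2$. So
this degree is $24\,\ell_1^4\ell_2^4$. Since
$\Tor_*[\M_4^{ct}]=2[\J_4]=16\lambda_1$, Lemma \ref{limit} gives
$$\int_{\A_4}\rho(2[\J_6])\wedge\beta
=\frac4{r_1}\cdot\frac{24\,r_5}8\int_{\M_4}\Tor^*\beta
=192\,\frac{r_5}{r_1}\int_{\A_4}\lambda_1\wedge\beta .$$
By (\ref{manin}), $192\,r_5/r_1=80$.
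\end{proof}

The same argument computes the next product locus, which has
codimension $8$.

\begin{corollary}\label{a2a4}
In $H^{16}(\A_6)$ one has
$$12\,[\A_2\times\A_4]=546\,\lambda_3\lambda_5
-125\,\lambda_3\,[\A_1\times\A_5].$$
\end{corollary}

\begin{proof}
Every class in $H^{14}_c(\A_4,\R)$ has a representative $\beta$ whose
support $K$ avoids the image of $\A_2\times\A_2$, which has real
dimension $12$. Take $M=\M_2^{ct}\times\A_4$ and
$\overline M=\Mb_2\times\A_4'$, so that $f_*[M]=[\A_2\times\A_4]$. Over
$K$ the second factor degenerates with torus rank at most one. As in
the two previous cases, it follows that $f$ is admissible over $K$.

Now $\Sigma$ has two parts. On the first, the curve of genus $2$ has
two non-separating nodes. There $W=0$, so there is no contribution. The
second is generically covered with degree $4$ by $\M_{1,2}\times\X_3$.
There $A_\tau=E\times B$ with $\dim E=1$, and $w_1$ runs over $E$ while
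$w_2$ runs over $B$. The fibre integral of $\Omega(\ell)$ is
$\ell_1^2\ell_2^6$. Lemma \ref{limit} and (\ref{manin}) give
$$\rho[\A_2\times\A_4]=\frac{r_3}{r_1}\,[\A_1\times\A_3]
=-\frac{125}{12}\,\lambda_3 .$$
For the last equality we used that the pure cohomology of $\A_4$ is
tautological (\cite{ht}), together with Lemma \ref{homological} and
(\ref{products}). By Theorem \ref{pure} and its proof, the class
$12[\A_2\times\A_4]+125\lambda_3P$ is tautological. So it equals its
projection, which by (\ref{products}) is
\[\frac{12\cdot3003+125\cdot2730}{691}\,\lambda_3\lambda_5
=546\,\lambda_3\lambda_5 .\qedhere\]
\end{proof}

\begin{remark}
The numbers $40$ and $-125/12$ were obtained from the periods of
$\Delta$, without using the projections of the three cycles on $\A_6$.
In both cases they cancel the denominator $691$ of those projections.
This gives an independent check on the signs and on the automorphism
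factors.
\end{remark}

\end{document}
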